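# The matrix–vector complexity of $\ell_p$–simplex games and $\ell_\infty$ regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many matrix–vector products a deterministic algorithm needs to solve a bilinear game between an $\ell_p$ ball and a simplex to accuracy $\varepsilon$. The answer is $\varepsilon^{-2/3}$ for $1\le p\le2$ and $\varepsilon^{-p/(p+1)}$ for $2\le p\le\infty$. It was previously known only for $p=1,2$. For $p=\infty$, which is box-constrained $\ell_\infty$ regression, we also prove an $\Omega(1/\varepsilon)$ lower bound for randomized algorithms, even if they may multiply by the entrywise absolute value of the matrix. Sherman's area-convexity rate is therefore optimal up to a logarithmic factor.

## 1. Introduction

Let $p\in[1,\infty]$ have conjugate exponent $q$, let $m,n\ge2$, and let $0<\varepsilon<1$. Let $X$ be a nonempty closed convex subset of the unit ball $B_p\subset\mathbb R^n$, and let $\Delta_m$ be the probability simplex. A matrix $A\in\mathbb R^{m\times n}$ is *admissible* if every row lies in $B_q$. Put
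$$L(x,y)=y^\top Ax+c^\top x-b^\top y,\qquad \operatorname{gap}(\bar x,\bar y)=\max_{y\in\Delta_m}L(\bar x,y)-\min_{x\in X}L(x,\bar y).$$

The algorithm knows $X,b,c$, but not $A$. A *query* returns $(Av,A^\top w)$ for real vectors $v,w$ of the algorithm's choice. The goal is a feasible pair with gap at most $\varepsilon$. This covers zero-sum games ($p=1$), hard-margin classification ($p=2$), and box–simplex games ($p=\infty$). Box–simplex games underlie fast approximation algorithms for maximum flow and optimal transport [She17, JT23].

Our lower bounds hold for the easier task of finding an $\varepsilon$-minimizer of
$$f_A(x)=\max_i\,(Ax)_i=\|Ax+\mathbf 1\|_\infty-1\qquad\text{over }B_p .$$

### Previous results

We consider bounds with at most polylogarithmic dependence on the dimensions.

**Upper bounds.** For $p\le2$, the methods of Nemirovski [Nem04] and Nesterov [Nes05] use $\tilde O(1/\varepsilon)$ queries. Karmarkar, O'Carroll and Sidford [KOS25, KOS26] improved this to $\tilde O(\varepsilon^{-2/3})$ for $p=1,2$. For $p>2$, smoothing followed by an optimal method for smooth minimization (see [GN15]) gives $\tilde O(\varepsilon^{-2p/(p+2)})$. For $p=\infty$, Sherman [She17] obtained $\tilde O(1/\varepsilon)$, which Jambulapati and Tian [JT23] sharpened to $O(\varepsilon^{-1}\log m)$. These two algorithms also query the entrywise absolute value $|A|$.

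**Lower bounds.** Kornowski and Shamir [KS26] proved the following for every $p\in[1,\infty]$. In dimensions polynomial in $T$, every deterministic $T$-query algorithm has error $\Omega\big((T\log(mn))^{-3/2}\big)$ on some admissible $f_A$. Wu and Fang [WF26] obtained randomized $\tilde\Omega(\varepsilon^{-2/3})$ bounds for $p=1,2$. Deterministic lower bounds for the related packing and covering problems appear in [PC26].

To our knowledge, a polynomial gap remained for every $p\notin\{1,2\}$. In particular, it was open whether Sherman's rate could be improved, as the $1/\varepsilon$ rate for zero-sum games was.

### New results

All implied constants are absolute, and $p/(p+1)$ means $1$ when $p=\infty$.

**Theorem 1.** A deterministic algorithm that queries only $A$ finds a pair with gap at most $\varepsilon$ using

- (a) $O\big((\Theta/\varepsilon)^{p/(p+1)}\big)$ queries if $2\le p\le\infty$, where $\Theta=\log m+\min\{p,\log n\}$;
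- (b) $O\big(\varepsilon^{-2/3}\log(mn)\big)$ queries if $1\le p<2$.

Part (a) also holds when $\mathbb R^n$ is a space of matrices and $\ell_p,\ell_q$ are replaced by the Schatten norms. This includes the spectral-norm ball.

**Theorem 2.** Let $2\le p\le\infty$ and let $K\ge1$ be an integer. In dimensions $m,n=O(K^2)$, every deterministic algorithm making fewer than $K$ queries has error at least $1/\big(3K(K+1)^{1/p}\big)$ on some admissible $f_A$.

**Theorem 3.** Let $p=\infty$ and let $K$ be a sufficiently large integer. There are $m,n\le K^{O(1)}$ for which no randomized algorithm making fewer than $K$ queries, each to $A$ or to $|A|$, finds a $\frac1{100K}$-minimizer of every admissible $f_A$ with probability at least $2/3$.

Together with [KS26] for $p<2$, these theorems determine the deterministic complexity for every $p$. The table omits logarithmic factors.

| Range | Previous upper bound | Previous lower bound | Tight bound |
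|---|---|---|---|
| $p=1,2$ | $\varepsilon^{-2/3}$ | $\varepsilon^{-2/3}$ | already known |
| $1<p<2$ | $\varepsilon^{-1}$ | $\varepsilon^{-2/3}$ | $\varepsilon^{-2/3}$ |
| $2<p<\infty$ | $\varepsilon^{-2p/(p+2)}$ | $\varepsilon^{-2/3}$ | $\varepsilon^{-p/(p+1)}$ |
| $p=\infty$ | $\varepsilon^{-2}$, or $\varepsilon^{-1}$ using $\lvert A\rvert$ | $\varepsilon^{-2/3}$ | $\varepsilon^{-1}$, also for randomized algorithms |

We count queries and make no claim about running time. We do not determine the randomized complexity for $2<p<\infty$. The polynomial in Theorem 3 has large degree, which we have not optimized.

### The main idea

The upper bound builds on the analysis of non-Euclidean SGD by Kovalev and Borodich [KB25]. They take trust-region steps in a non-Euclidean norm, but measure the error of the gradient estimator in one fixed *weighted Euclidean norm of trace one*. The algorithm never needs to know the weight.

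We apply this idea to the norms
$$\|e\|_y^2=\sum_i y_ie_i^2,\qquad y\in\Delta_m,$$
whose maximum over $y$ is $\|e\|_\infty^2$. Our step inequality holds for all weights $y$ at once, so the weight can be fixed in hindsight. Estimation errors $e_t$ then cost $\max_y\sum_t\|e_t\|_y^2$ instead of $\sum_t\|e_t\|_\infty^2$. Online regression on each row bounds the former independently of the number of steps.

Several other ingredients have precedents. Learning a model of $A$ from failed steps is due to [KOS25]. Penalizing each row by its squared error follows [CMS07, SL14]. The regression bound is in the style of [KW97], and the doubling penalty in Section 3.3 resembles the negative-regret device of [ALNS17]. Theorem 2 is a block version of the resisting-oracle chains of [Nem92, KS26]. Theorem 3 encodes pointer chasing [NW93] in a linear program whose links cannot be detected by short linear sketches.

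## 2. A trust-region step

For nonnegative vectors let $H(y,\omega)=\|\sqrt y-\sqrt\omega\|_2$. This is a metric, and $H^2(\cdot,\omega)$ is convex. On the simplex, $H^2(y,\omega)\le \mathrm{KL}(y\|\omega)$.

**Lemma 4.** Let $M$ be a known admissible matrix and put $E=A-M$. Let $u\in X$, $\omega\in\Delta_m$, $\lambda>0$ and $r=\lambda\varepsilon$. Let $d:X\to[0,\infty)$ be continuous and convex with $d(u)=0$. Suppose that
$$32\lambda\|x-u\|_p\le1\quad\text{on}\quad Z=\{x\in X:d(x)\le r\}.\tag{1}$$
With three queries one can find $\eta\in[0,\lambda]$, $\hat x,\tilde x\in Z$ and $\hat y\in\Delta_m$ with the following property. Writing $v=32\lambda(\hat x-u)$ and $v'=32\lambda(\tilde x-u)$, for all $(x,y)\in X\times\Delta_m$,
$$\eta\,[L(\hat x,y)-L(x,\hat y)-\varepsilon]\le \tfrac12d(x)+H^2(y,\omega)+\|Ev\|_y^2+\|Ev'\|_y^2-\tfrac r8 .\tag{2}$$
The queries reveal $A\hat x$, $A^\top\hat y$, $Av$ and $Av'$.

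*Proof.* Query $(u,\omega)$. This determines the model game
$$\hat L(x,y)=L(x,y)-\langle y-\omega,E(x-u)\rangle .$$
Let $D(x,y)=d(x)+H^2(y,\omega)$. We claim there are $\eta\in[0,\lambda]$ and $(\hat x,\hat y)$ with $D(\hat x,\hat y)\le r$ such that
$$\eta\,[\hat L(\hat x,y)-\hat L(x,\hat y)-\varepsilon]-\tfrac14(D(x,y)-r)\le0\quad\text{for all }(x,y).\tag{3}$$

The left side is continuous and concave in $(x,y)$. It is affine in $(\eta,\eta\hat x,\eta\hat y)$, which ranges over a compact convex set. For any fixed $(x,y)$ it can be made nonpositive: take $\eta=0$ if $D(x,y)\ge r$, and $(\eta,\hat x,\hat y)=(\lambda,x,y)$ otherwise. The minimax theorem proves the claim. Finding such a triple requires no further query.

Next query $(\hat x,\hat y)$. Let $\tilde x$ attain
$$\beta=\max_{x\in Z}\lambda\langle\omega-\hat y,E(x-u)\rangle\ge0,$$
and use the third query to obtain $A\tilde x$. By (1), the vectors $Ev$ and $Ev'$ have $\ell_\infty$ norm at most $2$.

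Fix $(x,y)$ and write $h=H(y,\omega)$. For $y'\in\Delta_m$ we have, coordinatewise,
$$y'-\omega=(\sqrt{y'}-\sqrt\omega)\big(2\sqrt y+(\sqrt{y'}-\sqrt y)+(\sqrt\omega-\sqrt y)\big).$$
So for $\|g\|_\infty\le2$, Cauchy–Schwarz gives
$$|\langle y'-\omega,g\rangle|\le 2H(y',\omega)\big(\|g\|_y+H(y',y)+h\big).\tag{4}$$

*Case $\beta>r/8$.* Reset $\eta$ to $0$. Apply (4) with $y'=\hat y$ and $g=Ev'$. Since $H(\hat y,\omega)\le\sqrt r$ and $H(\hat y,y)\le\sqrt r+h$,
$$4r<32\beta\le2\sqrt r\,\big(\|Ev'\|_y+\sqrt r+2h\big).$$
Thus $\sqrt r<\|Ev'\|_y+2h$. It follows that $r<5(\|Ev'\|_y^2+h^2)$, which gives (2).

*Case $\beta\le r/8$.* Replacing $\hat L$ by $L$ in (3) adds two terms. By (4) with $y'=y$, the first is
$$\eta\langle y-\omega,E(\hat x-u)\rangle\le\tfrac1{16}h(\|Ev\|_y+h)\le\tfrac18h^2+\|Ev\|_y^2 .$$
If $x\notin Z$, convexity gives $u+\frac r{d(x)}(x-u)\in Z$. Hence, for every $x\in X$, the second is
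$$\eta\langle\omega-\hat y,E(x-u)\rangle\le\beta\max\{1,d(x)/r\}\le\tfrac18(r+d(x)).$$
Adding these bounds to (3) gives (2). ∎

## 3. Proof of Theorem 1

We use two standard facts. Both also hold for Schatten norms; see [BCL94].

**(F1)** For $2\le s<\infty$, $\ \|\frac{x+u}2\|_s^s+\|\frac{x-u}2\|_s^s\le\frac12(\|x\|_s^s+\|u\|_s^s)$.

**(F2)** For $1<s\le2$, the function $\frac12\|\cdot\|_s^2$ is $(s-1)$-strongly convex with respect to $\|\cdot\|_s$.

We apply (F1) through a *midpoint argument*. Suppose $u$ minimizes $\phi$ on a convex set containing $x$, and $\phi(\frac{x+u}2)\le\frac12(\phi(x)+\phi(u))-g$ with $g\ge0$. Then $\phi(x)\ge\phi(u)+g$.

### 3.1 The algorithm

We specify below a number $\lambda$, convex functions $R,\chi_t,d_t\ge0$ on $X$, and admissible models $M_t$. Put $r=\lambda\varepsilon$ and $E_t=A-M_t$. Start from
$$F_1(x,y)=-R(x)-\sum_iy_i\log(my_i)\le0 .$$
For $t=1,\dots,T$:

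1. Let $(u_t,\omega_t)$ maximize $F_t$ on $X\times\Delta_m$, and call the maximum $\Phi_t$.
2. Apply Lemma 4 to $M_t,u_t,\omega_t,d_t$, obtaining $\eta_t,\hat x_t,\tilde x_t,\hat y_t,v_t,v_t'$.
3. Set
$$F_{t+1}(x,y)=F_t(x,y)+\eta_t[L(\hat x_t,y)-L(x,\hat y_t)-\varepsilon]-\|E_tv_t\|_y^2-\|E_tv_t'\|_y^2-\chi_t(x).$$

The output is $(\bar x,\bar y)=\Lambda^{-1}\sum_t\eta_t(\hat x_t,\hat y_t)$, where $\Lambda=\sum_t\eta_t$. The algorithm makes $3T$ queries.

Every $F_t$ is known to the algorithm and is the sum of a function of $x$ and a function of $y$. The latter is an affine function plus the entropy, so
$$F_t(x,y)=F_t(x,\omega_t)-\mathrm{KL}(y\|\omega_t).$$
We will choose $d_t$ so that $F_t(x,\omega_t)\le\Phi_t-d_t(x)$. Then (2) implies
$$F_{t+1}(x,y)\le\Phi_t-\tfrac r8-\tfrac12d_t(x)-\chi_t(x).\tag{5}$$

Define
$$\Gamma=\max_{y\in\Delta_m}\sum_{t\le T}\big(\|E_tv_t\|_y^2+\|E_tv_t'\|_y^2\big).$$
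Evaluating $F_{T+1}$ at the best responses to the output gives
$$\Lambda\,(\operatorname{gap}(\bar x,\bar y)-\varepsilon)\le\Phi_{T+1}+\Gamma+\log m+\max_X\Big(R+\sum_t\chi_t\Big).\tag{6}$$
If $\Lambda=0$, the same inequality holds with left side $0$. It therefore suffices to make the right side negative, since this forces both $\Lambda>0$ and $\operatorname{gap}(\bar x,\bar y)<\varepsilon$.

The model is built row by row. For a row $a$ of $A$, the function
$$\ell_t(z)=\langle z-a,v_t\rangle^2+\langle z-a,v_t'\rangle^2$$
is known after round $t$. The corresponding row $z_t$ of $M_t$ minimizes
$$G_t(z)=\psi_t(z)+\sum_{s<t}\ell_s(z)\qquad\text{over }B_q,$$
for a regularizer $\psi_t\ge0$ given below. Write $\Psi_t=G_t(z_t)$. Then $\Psi_1\ge0$, and $\Psi_{T+1}\le\psi_{T+1}(a)$ because $\ell_s(a)=0$. Moreover, $\Gamma$ is the maximum over the rows of $\sum_t\ell_t(z_t)$.

### 3.2 The case $p\ge2$

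Take $\chi_t=0$. For $p=\infty$, take $R=d_t=0$ and $\lambda=1/64$, so that (1) holds. For $p<\infty$, take
$$R(x)=\Theta\|x\|_p^p,\qquad d_t(x)=\Theta\big\|\tfrac{x-u_t}2\big\|_p^p,\qquad\lambda=\tfrac1{64}(\Theta/\varepsilon)^{1/(p+1)} .$$
The midpoint argument gives $F_t(x,\omega_t)\le\Phi_t-d_t(x)$. If $d_t(x)\le r$, then
$$\|x-u_t\|_p\le2(r/\Theta)^{1/p}\le2(\varepsilon/\Theta)^{1/(p+1)}=\frac1{32\lambda},$$
so (1) holds. In both cases, (5) gives $\Phi_{T+1}\le-Tr/8$.

Let $p_0=\min\{p,\max\{2,\log n\}\}$, with conjugate $q_0$. Then $\|z\|_{q_0}\le\|z\|_q\le e\|z\|_{q_0}$. Take $\psi_t(z)=e^2(p_0-1)\|z\|_{q_0}^2$. By (F2) and $\|v_t\|_p,\|v_t'\|_p\le1$, every $z\in B_q$ satisfies
$$G_t(z)-\Psi_t\ge\|z-z_t\|_q^2\ge\tfrac12\langle z-z_t,v_t\rangle^2+\tfrac12\langle z-z_t,v_t'\rangle^2 .$$
Add $\ell_t(z)$ and use $\frac12\alpha^2+\beta^2\ge\frac13(\beta-\alpha)^2$. This gives $\Psi_{t+1}\ge\Psi_t+\frac13\ell_t(z_t)$. Summing over $t$ yields $\Gamma\le3e^2p_0=O(\Theta)$.

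The right side of (6) is thus at most $-Tr/8+O(\Theta)$. It is negative for some
$$T=O(\Theta/r)=O\big((\Theta/\varepsilon)^{p/(p+1)}\big).$$
This argument and Lemma 4 use only duality, (F1), (F2) and the comparison of the $q$- and $q_0$-norms. They therefore apply verbatim to Schatten norms. This proves (a).

### 3.3 The case $1\le p<2$

Here we use a second weighted Euclidean norm, on the $x$ side. Its weights grow over time, and $\chi_t$ pays for their growth.

**The regularizer.** Put $\gamma=2/p-1\in(0,1]$, so that $\gamma+2/q=1$. Define the convex functions
$$w_j(x)=(|x_j|+n^{-1/p})^p .$$
They satisfy $\sum_jw_j(x)\le4$ on $B_p$. Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(s)=(|s|+n^{-1/p})^{p-2}$. For $|s|\le1$,
$$|\varphi'(s)|\le(|s|+n^{-1/p})^{p-1}\log(1+n).$$
Hence $R_0(x)=\sum_j\varphi(x_j)$ lies in $[0,4\log(1+n)]$ on $B_p$.

Let $V(x,u)=R_0(x)-R_0(u)-\langle\nabla R_0(u),x-u\rangle$. Taylor's theorem gives
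$$\sum_j(x_j-u_j)^2\nu_j^{-\gamma}\le2V(x,u)\quad\text{whenever }\nu\ge\max\{w(x),w(u)\}\text{ coordinatewise}.\tag{7}$$
Taking $\nu=\max\{w(x),w(u)\}$, we deduce for $x,u\in B_p$ that
$$\|x-u\|_p^2\le16V(x,u),\qquad H^2(w(x),w(u))\le2V(x,u).\tag{8}$$
The first bound uses Hölder's inequality $\|v\|_p^2\le\|\nu\|_1^\gamma\sum_jv_j^2\nu_j^{-\gamma}$. The second uses $|\alpha^{p/2}-\beta^{p/2}|\le|\alpha-\beta|\max\{\alpha,\beta\}^{p/2-1}$ for $\alpha,\beta>0$.

Take
$$R=2^{11}R_0,\qquad d_t(x)=2^{11}V(x,u_t),\qquad\lambda=\tfrac12\varepsilon^{-1/3}.$$
The function $-F_t(\cdot,\omega_t)$ is $R$ plus a convex function. Optimality of $u_t$ therefore gives $F_t(x,\omega_t)\le\Phi_t-d_t(x)$. Since $\lambda^2r=1/8$, the condition $d_t(x)\le r$ implies $(32\lambda)^2V(x,u_t)\le1/16$. So (1) follows from (8).

**The weights.** Let $\nu_0=\mathbf 1/n$. After step 2 of round $t$, put
$$\bar w=\max\{w(u_t),w(\hat x_t),w(\tilde x_t)\},\qquad J_t=\{j:\bar w_j>\nu_{t-1,j}\}.$$
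Set $\nu_{t,j}=2\bar w_j$ for $j\in J_t$, and $\nu_{t,j}=\nu_{t-1,j}$ otherwise. Let
$$N_t=\|\nu_t\|_1,\qquad\chi_t(x)=32\sum_{j\in J_t}w_j(x).$$
Each update at least doubles a weight, and all weights stay in $[1/n,8]$. Hence $\sum_t\chi_t\le128\log_2(8n)$ on $X$. Since $\nu_t\ge\bar w$, inequality (7) gives
$$\sum_jv_{t,j}^2\,\nu_{t,j}^{-\gamma}\le\tfrac18,\quad\text{and likewise for }v_t'.\tag{9}$$

For any $x\in X$, the triangle inequality and (8) give
$$\sum_{j\in J_t}\bar w_j\le4\Big(\sum_{j\in J_t}w_j(x)+\sum_{x'\in(x,\hat x_t,\tilde x_t)}H^2(w(x'),w(u_t))\Big)\le4\Big(\sum_{j\in J_t}w_j(x)+\frac{2d_t(x)+4r}{2^{11}}\Big).$$
As $N_t-N_{t-1}\le2\sum_{j\in J_t}\bar w_j$, we obtain
$$4(N_t-N_{t-1})\le\chi_t(x)+\tfrac1{32}d_t(x)+\tfrac r{16}.$$
Inserting this into (5) and summing over $t$,
$$\Phi_{T+1}\le-\tfrac{Tr}{16}-4(N_T-1).\tag{10}$$

**The regression.** Take $\psi_t(z)=\|z\|_q^q+\sum_j\nu_{t-1,j}^\gamma z_j^2$. When $q=\infty$, omit the $q$-th power terms here and below. For $z\in B_q$ put $\delta=(z-z_t)/2$. The midpoint argument gives
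$$G_t(z)-\Psi_t\ge\|\delta\|_q^q+\sum_j\nu_{t-1,j}^\gamma\delta_j^2 .$$
By subadditivity of $s\mapsto s^\gamma$ and Young's inequality,
$$(\nu_{t,j}^\gamma-\nu_{t-1,j}^\gamma)\delta_j^2\le(\nu_{t,j}-\nu_{t-1,j})^\gamma\delta_j^2\le(\nu_{t,j}-\nu_{t-1,j})+|\delta_j|^q .$$
For $q=\infty$ this holds because $\gamma=1$ and $|\delta_j|\le1$. With (9) and Cauchy–Schwarz, we get
$$G_t(z)-\Psi_t+(N_t-N_{t-1})\ge\sum_j\nu_{t,j}^\gamma\delta_j^2\ge\langle z-z_t,v_t\rangle^2+\langle z-z_t,v_t'\rangle^2 .$$
Since $G_{t+1}\ge G_t+\ell_t$, it follows that
$$\Psi_{t+1}\ge\Psi_t+\tfrac12\ell_t(z_t)-(N_t-N_{t-1}).$$
Hölder's inequality gives $\psi_{T+1}(a)\le1+N_T^\gamma\le1+N_T$. Summing over $t$ yields $\Gamma\le4N_T$.

By (10), the terms in $N_T$ cancel in (6), whose right side is at most $-Tr/16+O(\log(mn))$. Since $r=\frac12\varepsilon^{2/3}$, this proves (b). ∎

## 4. Proof of Theorem 2

Split the coordinates of $x$ into a single coordinate $x_0$ and $K$ blocks of size $K+1$. Let $u_0$ be the standard basis vector of $x_0$. For $k=1,\dots,K$ we will choose:

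- a vector $u_k$ supported on block $k$, with $\|u_k\|_q=1$;
- a vector $w_k\in\mathbb R^{K(K+1)}$ supported on the $k$-th block of size $K+1$, with $\|w_k\|_\infty=1$.

Set
$$C=\sum_{k=1}^Kw_k(u_k-u_{k-1})^\top,\qquad A=\frac13\left(\begin{bmatrix}C\\-C\end{bmatrix}-\frac1K\mathbf 1u_0^\top\right).$$
Then $A$ is admissible, and
$$3f_A(x)=\max_k|\langle u_k-u_{k-1},x\rangle|-x_0/K .$$

A query to $A$ can be answered from one query to $C$. We may assume there are exactly $K-1$ such queries $(x^t,y^t)$. Denote the output by $x^K$ and put $y^K=0$. On receiving $(x^t,y^t)$, choose $u_t\perp x^1,\dots,x^t$ and $w_t\perp y^1,\dots,y^t$. This is possible because each block has dimension $K+1>t$. Whatever the later choices are,
$$Cx^t=\sum_{k\le t}w_k\langle u_k-u_{k-1},x^t\rangle,\qquad C^\top y^t=\sum_{k<t}(u_k-u_{k-1})\langle w_k,y^t\rangle .$$
So each query can be answered at once, consistently with the final matrix.

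The output satisfies $\langle u_K,x^K\rangle=0$, so telescoping gives $f_A(x^K)\ge0$. On the other hand, the $u_k$ have disjoint supports. Hence some $x\in B_p$ has $\langle u_k,x\rangle=(K+1)^{-1/p}$ for all $0\le k\le K$. This point has $f_A(x)=-1/\big(3K(K+1)^{1/p}\big)$. ∎

Embedding vectors as diagonal matrices gives the same lower bound for Schatten norms.

## 5. Proof of Theorem 3

We now build a chain that is fixed before the algorithm runs. Each link is a random permutation encoded by linear inequalities. The encoding is chosen so that fewer than $K$ queries reveal almost nothing about the image of a typical label.

Notation in this section is independent of Sections 2–4. Asymptotics are for $K\to\infty$, and $\mathsf H$ and $I$ denote Shannon entropy and mutual information. Fix a prime $s\in[K^{46},2K^{46}]$ and put
$$\ell=K^{13},\quad k=K^{15},\quad\delta=\ell/k=K^{-2},\quad N=K^{140},\quad Q=N^3,\quad U=\mathbb F_s^2 .$$

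### 5.1 Pairs that sketches cannot link

For $u,u'\in U$, write $u\sim u'$ if $u_2+u_2'=u_1u_1'$. Every point has $s$ neighbours. Two distinct points have one common neighbour if their first coordinates differ, and none otherwise. The square of the adjacency matrix is therefore at most $s\,\mathrm{Id}+\mathbf 1\mathbf 1^\top$ in the semidefinite order.

Give $U$ the uniform probability measure. Let $\mathsf T$ be the operator averaging over neighbours, and let $\mathsf J$ average over all of $U$. Then $\mathsf D=\mathsf T-\mathsf J$ is self-adjoint on $L_2(U)$ and has norm at most $\rho=s^{-1/2}$.

A *linked pair* $(S,S')\in U^k\times U^k$ has independent coordinate pairs $(S_j,S_j')$. For $j\le k-\ell$, the pair is uniform subject to $S_j\sim S_j'$. The last $\ell$ pairs are uniform on $U\times U$. Each of $S$ and $S'$ is uniform on $U^k$.

A *sketch* is a function on $U^k$ that is invariant under permutations of its arguments and takes at most $e^B$ values, where $B=K\log(2kQ+1)=O(K\log K)$.

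**Lemma 5.** For large $K$, any two sketches $h,h'$ satisfy $I(h(S);h'(S'))\le K^{-6}$.

*Proof.* In hybrid $j$, let the first $j$ coordinate pairs be random edges and the rest be uniform on $U\times U$. Hybrid $0$ makes $S,S'$ independent, and hybrid $k-\ell$ is the linked pair. We compare hybrids $j-1$ and $j$ for $1\le j\le k-\ell$.

Condition on the prefixes $S_{<j},S'_{<j}$, whose joint law is the same in both hybrids. For each value $o$ of $h$, define
$$g_o(u)=\Pr(h(S)=o\mid S_{<j},S_j=u),\qquad\bar g_o=\mathbb E_ug_o(u).$$
Split $g_o=g_o^-+g_o^+$, where $g_o^-=\min\{g_o,2\bar g_o\}$. Let $\phi=\sum_og_o^+$, which takes values in $[0,1]$. Define the primed objects in the same way.

The $\ell_1$ distance between the two conditional laws of $(h(S),h'(S'))$ is $\sum_{o,o'}|\langle g_o,\mathsf Dg'_{o'}\rangle|$. Write
$$\langle g_o,\mathsf Dg'_{o'}\rangle=\langle g_o,\mathsf Dg'^-_{o'}\rangle+\langle\mathsf Dg_o^-,g'^+_{o'}\rangle+\langle g_o^+,\mathsf Dg'^+_{o'}\rangle .$$
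Since $\sum_og_o=1$, the first terms contribute at most
$$\sum_{o'}\|\mathsf Dg'^-_{o'}\|_{L_1}\le\rho\sum_{o'}2\bar g'_{o'}=2\rho .$$
The second terms likewise contribute at most $2\rho$. The third terms contribute at most $\langle\phi,\mathsf T\phi'\rangle+\langle\phi,\mathsf J\phi'\rangle$.

Now average over the prefixes, regarding $\phi,\phi'$ as functions on $U^j$. The operators $\mathsf T^{\otimes j}$ and $\mathsf T^{\otimes(j-1)}\otimes\mathsf J$ fix constants and have norm at most $\rho$ on mean-zero functions. So each of the last two inner products has average at most $\mathbb E\phi\,\mathbb E\phi'+\rho$.

The elementary inequality $(t-2)_+\le t\log t-t+1$, applied to $t=g_o/\bar g_o$, gives
$$\mathbb E\phi\le I(S_j;h(S)\mid S_{<j}).$$
By symmetry of $h$, the quantity $I(S_i;h(S)\mid S_{<j})$ is the same for all $i\ge j$. By independence of the $S_i$, these quantities sum to at most $\mathsf H(h(S))\le B$. There are at least $\ell$ of them, so $\mathbb E\phi\le B/\ell$. The same holds for $\phi'$.

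Summing over the hybrids, the joint law of $(h(S),h'(S'))$ is within total variation distance
$$\theta=k(3\rho+B^2/\ell^2)=O(K^{-8})$$
of the product of its marginals. The mutual information is the difference between the entropies of these two laws. By Fano's inequality applied to a maximal coupling, it is at most $2B\theta+O(\theta\log(1/\theta))=O(K^{-7}\log K)$. ∎

### 5.2 The instance

A *gadget* consists of a uniformly random permutation $\tau$ of $[N]$ and lists $S_\alpha,S'_\beta\in U^k$ for $\alpha,\beta\in[N]$. Given $\tau$, the pairs $(S_\alpha,S'_{\tau(\alpha)})$ are independent linked pairs. Let $P,P'\in\mathbb R^{N\times U}$ have as rows the empirical distributions of the $S_\alpha$ and the $S'_\beta$, respectively.

Draw $K$ independent gadgets, with permutations $\tau_t$ and matrices $P_t,P_t'$. Put $\alpha_0=1$ and $\alpha_t=\tau_t(\alpha_{t-1})$. For each of the $2K$ matrices $P$, let
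$$\tilde P=P+\frac\delta{2|U|}\mathbf 1\mathbf 1^\top+\frac1N\Xi,$$
where $\Xi$ is a fresh matrix of independent standard Gaussians.

The variable $x$ consists of a scalar $x_0$, vectors $z^0,\dots,z^K\in\mathbb R^N$, and vectors $\xi^t,\zeta^t\in\mathbb R^U$ for $1\le t\le K$. Consider the following linear forms, for all $1\le t\le K$, all $\alpha,\beta\in[N]$ and all $u\sim u'$:
$$x_0-z^0_1;\tag{11}$$
$$z^{t-1}_\alpha-(\tilde P_t\xi^t)_\alpha,\qquad\xi^t_u-\zeta^t_{u'},\qquad(\tilde P_t'\zeta^t)_\beta-z^t_\beta;\tag{12}$$
$$-z^K_\beta,\qquad\frac1N\sum_{\beta'}z^K_{\beta'}.\tag{13}$$
Let $V(x)$ be their maximum. By (13), $V(x)\ge0$. Put $\kappa=1/(10K)$, and let $A$ have one row $\frac13(\text{form}-\kappa x_0)$ for each form. Then $m,n\le K^{O(1)}$ and
$$3f_A(x)=V(x)-\kappa x_0 .$$

Call the instance *good* if both of the following hold.

1. All entries of every $\tilde P-P$ lie in $[0,\delta/|U|]$.
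2. In each gadget $t$, for every $\beta\ne\alpha_t$, fewer than $\ell$ entries of $S'_\beta$ are adjacent to an entry of $S_{\alpha_{t-1}}$.

Condition 1 holds with probability $1-o(1)$ by a Gaussian tail bound. For condition 2, the two lists are independent given the permutations, and the neighbours of one list form at most a $k/s$ fraction of $U$. The failure probability is therefore at most $KN\binom k\ell(k/s)^\ell=o(1)$.

A good instance is admissible. Its matrices $\tilde P$ are nonnegative, so $A$ and $|A|$ both consist of known entries and the blocks $\pm\tilde P/3$. A query to either can thus be answered in one *round*, meaning one right product and one left product with each $\tilde P$. On other instances we answer using the same formulas. We run the algorithm for at most $K-1$ rounds.

**Lemma 6.** Let $K$ be large, let the instance be good, and let $x\in B_\infty$ be a $\frac1{100K}$-minimizer of $f_A$. Then $\{\beta:z^K_\beta\ge1/4\}$ contains $\alpha_K$ and has at most $4\kappa N$ elements.

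*Proof.* First consider the point with $x_0=1$ and $z^t=e_{\alpha_t}$, where $\xi^t$ is the indicator of the entries of $S_{\alpha_{t-1}}$ in gadget $t$, and $\zeta^t$ is the indicator of their neighbours. Goodness gives $V\le2\delta$ at this point.

The given $x$ therefore satisfies
$$V(x)-\kappa x_0\le2\delta-\kappa+\tfrac3{10}\kappa\le-\kappa/2 .$$
Since $V(x)\ge0$ and $x_0\le1$, we get $x_0\ge1/2$ and $V(x)\le\kappa/2$.

Matching the first $k-\ell$ entries of a linked pair gives
$$(P'_t\zeta^t)_{\alpha_t}\ge(P_t\xi^t)_{\alpha_{t-1}}-V(x)-2\delta .$$
Replacing $P$ by $\tilde P$ changes each of the two products by at most $\delta$. So (12) gives $z^t_{\alpha_t}\ge z^{t-1}_{\alpha_{t-1}}-3V(x)-4\delta$. With (11),
$$z^K_{\alpha_K}\ge\tfrac12-(3K+1)\kappa/2-4K\delta\ge\tfrac14 .$$
By (13), the numbers $z^K_\beta+V(x)$ are nonnegative and have average at most $\kappa$. Markov's inequality bounds the size of the set. ∎

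Suppose Theorem 3 fails for arbitrarily large $K$. Then an algorithm using $K-1$ rounds outputs, with probability at least $2/3-o(1)$, a set of size at most $4\kappa N$ that contains $\alpha_K$. We show that this is impossible.

### 5.3 Removing infinite precision

In a *digital round*, for each noiseless matrix $P$, the algorithm chooses an integer vector $v\in\{-Q,\dots,Q\}^U$ and a vector $y\in\mathbb R^N$ with $\|y\|_2\le1$. It receives $Pv$ and $\lfloor QP^\top y\rfloor$. We simulate each ordinary round by one digital round.

Condition on the gadgets, subtract the known shift from each $\tilde P$, and process the products one at a time. Let $\mathcal V$ and $\mathcal Y$ be the spans of the earlier right and left queries to a given $\tilde P$. Given the history, the block of $\Xi$ from $\mathcal V^\perp$ to $\mathcal Y^\perp$ is still standard Gaussian. This standard fact follows by induction from rotation invariance: in suitable bases, each new product reveals one column or row of that block. See also [WF26].

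By linearity, we may assume that a new right query $v$ is a unit vector orthogonal to $\mathcal V$. The component of its answer in $\mathcal Y$ is already known. The remaining component is distributed as the projection onto $\mathcal Y^\perp$ of $Pv+g/N$, where $g$ is a fresh standard Gaussian vector.

The simulator samples $g$ itself and replaces $Pv$ by $P\lfloor Qv\rfloor/Q$. This moves the mean by at most $\sqrt N/Q$ in Euclidean norm. It therefore changes the law of the answer by at most $N^{3/2}/Q=N^{-3/2}$ in total variation. Left queries are treated in the same way, using $\lfloor QP^\top y\rfloor/Q$ and $|U|\le N$.

There are at most $4K^2$ products, so the joint law of the gadgets and the output changes by $o(1)$. Fixing all random choices of the simulator and the algorithm, we obtain a *deterministic digital* algorithm with $K-1$ rounds and success probability at least $2/3-o(1)$.

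### 5.4 One gadget

A *view* $W$ of a gadget is a list of digital queries to $P,P'$ together with their answers. Condition the gadget on being consistent with $W$. Let $\Delta(W,\alpha)\in[0,1]$ be the total variation distance between the resulting law of $\tau(\alpha)$ and the uniform law.

**Lemma 7.** Let $K$ be large. If $W$ is produced by a deterministic algorithm in at most $K$ digital rounds on one gadget, then
$$\frac1N\sum_\alpha\mathbb E\,\Delta(W,\alpha)\le2K^{-3/2}.$$

*Proof.* Let $C$ list the right queries and the left answers. It takes values in a set $\mathcal C$ with
$$\log|\mathcal C|=O(K|U|\log N)=O(K^{93}\log K).$$
Each $c\in\mathcal C$ defines sketches $h_c,h_c'$, which record the averages of the right query vectors over a list. The right answers are exactly
$$O=\big((h_C(S_\alpha))_\alpha,\ (h_C'(S'_\beta))_\beta\big).$$
Left queries are determined by earlier answers, so we may identify $W$ with $(C,O)$.

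For fixed $c$, let $\nu_c$ be the law of $(h_c(S),h_c'(S'))$ for a linked pair, and let $\mu_c,\mu_c'$ be its marginals. Then
$$\Pr(C=c,\ O=(o,o')\mid\tau)\le\prod_\alpha\nu_c(o_\alpha,o'_{\tau(\alpha)}).$$
For every probability law $\pi$ on the possible values of $(C,O)$, we have $I(\tau;W)\le\mathbb E\log\frac{\Pr(W\mid\tau)}{\pi(W)}$. Choose
$$\pi(c,o,o')=|\mathcal C|^{-1}\prod_\alpha\mu_c(o_\alpha)\prod_\beta\mu_c'(o'_\beta).$$
This gives
$$I(\tau;W)\le\log|\mathcal C|+\mathbb E\max_{c\in\mathcal C}\sum_\alpha\log\frac{\nu_c}{\mu_c\otimes\mu_c'}\big(h_c(S_\alpha),h_c'(S'_{\tau(\alpha)})\big).$$

For fixed $c$, the $N$ summands are independent, and each has mean at most $K^{-6}$ by Lemma 5. They are bounded in absolute value by $2k\log|U|$, since both numerator and denominator lie in $[|U|^{-2k},1]$. Hoeffding's lemma and the usual bound on the expected maximum of subgaussian variables give
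$$I(\tau;W)\le\log|\mathcal C|+NK^{-6}+2k\log|U|\sqrt{2N\log|\mathcal C|}\le2NK^{-6}.$$

For any set $J\subset[N]$ of size $N/K^3$,
$$\sum_{\alpha\in J}\mathsf H(\tau(\alpha)\mid W)\ge\mathsf H(\tau|_J)-I(\tau;W)\ge|J|\big(\log(N-|J|)-2K^{-3}\big)\ge|J|(\log N-4K^{-3}).$$
Partition $[N]$ into such sets. The relative entropy of the conditional law of $\tau(\alpha)$ from the uniform law, averaged over $\alpha$ and $W$, is then at most $4K^{-3}$. Pinsker's and Jensen's inequalities finish the proof. ∎

### 5.5 The chain

Let $\Pi_t$ be the transcript of the first $t$ rounds of the deterministic digital algorithm. The event that a given transcript occurs is a product of events on the separate gadgets. So, given $\Pi_t$, the gadgets are independent, and each is conditioned only on its own view.

Let $\epsilon_t$ be the expected total variation distance between the law of $\alpha_{t+1}$ given $\Pi_t$ and the uniform law. Clearly $\epsilon_0=0$.

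Fix $1\le t\le K-1$, and let $W$ be the view of gadget $t+1$ after $t$ rounds. The label $\alpha_t$ depends only on gadgets $1,\dots,t$. Conditioning on it in addition to $\Pi_t$, and using convexity of total variation, gives
$$\epsilon_t\le\mathbb E\,\Delta(W,\alpha_t).$$

The queries of round $t$ are determined by $\Pi_{t-1}$. Given $\Pi_{t-1}$, the view $W$ is therefore a function of gadget $t+1$ alone, and so it is independent of $\alpha_t$. Replacing $\alpha_t$ by a uniform label changes the expectation by at most $\epsilon_{t-1}$. Hence
$$\epsilon_t\le\epsilon_{t-1}+\frac1N\sum_\alpha\mathbb E\,\Delta(W,\alpha)\le\epsilon_{t-1}+2K^{-3/2}.$$
For the last inequality, fix all the other gadgets and apply Lemma 7.

Thus $\epsilon_{K-1}\le2K^{-1/2}$. The output set is a function of $\Pi_{K-1}$. The probability that it has size at most $4\kappa N$ and contains $\alpha_K$ is therefore at most $4\kappa+2K^{-1/2}=o(1)$. This contradicts the success probability $2/3-o(1)$ and proves Theorem 3. ∎

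## References

- [ALNS17] A. Agarwal, H. Luo, B. Neyshabur, R. Schapire. Corralling a band of bandit algorithms. COLT 2017.
- [BCL94] K. Ball, E. Carlen, E. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. *Invent. Math.* 115, 1994.
- [CMS07] N. Cesa-Bianchi, Y. Mansour, G. Stoltz. Improved second-order bounds for prediction with expert advice. *Machine Learning* 66, 2007.
- [GN15] C. Guzmán, A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. *J. Complexity* 31, 2015.
- [JT23] A. Jambulapati, K. Tian. Revisiting area convexity: faster box-simplex games and spectrahedral generalizations. arXiv:2303.15627.
- [KB25] D. Kovalev, E. Borodich. Non-Euclidean SGD for structured optimization: unified analysis and improved rates. arXiv preprint, November 2025.
- [KOS25] I. Karmarkar, L. O'Carroll, A. Sidford. Solving zero-sum games with fewer matrix-vector products. FOCS 2025; arXiv:2509.04426.
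- [KOS26] I. Karmarkar, L. O'Carroll, A. Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347.
- [KS26] G. Kornowski, O. Shamir. The oracle complexity of simplex-based matrix games. arXiv:2412.06990v4, 2026.
- [KW97] J. Kivinen, M. Warmuth. Exponentiated gradient versus gradient descent for linear predictors. *Inform. and Comput.* 132, 1997.
- [Nem92] A. Nemirovski. Information-based complexity of linear operator equations. *J. Complexity* 8, 1992.
- [Nem04] A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. *SIAM J. Optim.* 15, 2004.
- [Nes05] Yu. Nesterov. Smooth minimization of non-smooth functions. *Math. Program.* 103, 2005.
- [NW93] N. Nisan, A. Wigderson. Rounds in communication complexity revisited. *SIAM J. Comput.* 22, 1993.
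- [PC26] Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805.
- [She17] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
- [SL14] J. Steinhardt, P. Liang. Adaptivity and optimism: an improved exponentiated gradient algorithm. ICML 2014.
- [WF26] W. Wu, C. Fang. Randomized matvec lower bounds for simplex-based matrix games. arXiv:2610.02095.
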